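\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\Jb}{\overline{\mathcal J}}
\newcommand{\tf}{\mathfrak t}
\newcommand{\cf}{\mathfrak c}
\newcommand{\gf}{\mathfrak g}
\newcommand{\rf}{\mathfrak r}
\newcommand{\mf}{\mathfrak m}
\newcommand{\Vl}{V^{\mathrm{loc}}}
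\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\dv}{div}

\title[Hitchin fibres and intermediate Jacobians]
{Singular Hitchin fibres and compactified intermediate Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

This paper carries the abelianization of Higgs bundles on a curve, for simply
laced groups, from the regular Higgs bundles to the entire Hitchin fibre. An
integral cameral curve determines a threefold with terminal singularities. We
prove that the Hitchin fibre is a compactified intermediate Jacobian of this
threefold, and that the compactification is dictated by the analytic types of
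the singular points. The group and the projection to the curve can both be
forgotten.

The construction therefore applies to threefolds which have no relation to Higgs
bundles. It compactifies the intermediate Jacobians of every projective family
of $\QQ$-factorial terminal threefolds with smooth total space. It also completes
the Calabi--Yau integrable system of Donagi and Markman, across all such
threefolds, to a proper Lagrangian fibration on a symplectic orbifold.

\subsection{Abelianization: spectral curves and threefolds}
For $GL(n)$, the Higgs bundles with a given integral spectral curve are the
torsion free sheaves of rank one on that curve \cite{BNR}. The regular ones are
the line bundles. This description has three features. It covers the whole
fibre. It refers only to the abstract curve, so that one curve with two
projections gives the same Hitchin fibre for two different groups. And it makes
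sense for all curves with planar singularities, spectral or not.

For an arbitrary group, Donagi and Gaitsgory \cite{DG} described the
\emph{regular} Higgs bundles by means of the cameral cover. When the cover is
singular, they generally form only a non-compact open part of the fibre. Ng\^o
\cite{Ng} expressed the whole fibre through affine Springer fibres, but these are
defined inside the loop group of $G$. Our aim is to recover the three features
above for groups of type $ADE$.

The role of the spectral curve is played by a threefold. The space $\tf/W$ is
the base of the semiuniversal deformation of a Du Val singularity. Pulling this
deformation back by a point $a$ of the Hitchin base gives a threefold $Z_a$
fibred over the curve. In type $A$ its equation is $uv=\det(z-\phi)$. The
singular points which occur on the $Z_a$ are exactly the isolated compound
Du Val (cDV) points, that is, the Gorenstein terminal threefold singularities.

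\subsection{Outline of the results}
The abelian data that we use consist of:
\begin{itemize}
\item a family of threefolds with cDV points over a manifold $B$, of which only
the germs at the singular points matter;
\item a vector bundle $V$ on $B$ and, off the discriminant, a lattice
$\Lambda\subset V$ which contains the vanishing cycles with their correct
periods.
\end{itemize}
We call this a \emph{period system} (Definition~\ref{period}). There are three
main statements.

First, each cDV point has a \emph{local model} $N$ (Theorem~\ref{local}). This is
a manifold, flat over the semiuniversal base, whose general fibre is the torus
$H_3(\text{Milnor fibre})\otimes\CC^*$. For a node it is the universal cover of
the Tate curve.

Second, the family of tori $V/\Lambda$ of any period system has a canonical flat
and proper extension $\Jb$ over $B$, which is locally a quotient of $V\times_BN$
(Theorem~\ref{compact}). The tori need not be algebraic.

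Third, this extension is rigid: under mild assumptions, every smooth projective
model with irreducible fibres coincides with it (Theorem~\ref{rigid}). In
particular the Hitchin fibration, over the whole locus of integral cameral
curves and with all its non-regular Higgs bundles, is the space $\Jb$ of the
threefolds $Z_a$ (Corollary~\ref{hitchin}).

We obtain $N$ as a slice of the universal cover of one auxiliary Hitchin system.
The main difficulty is that a cDV point has many Du Val hyperplane sections, of
different Dynkin types, and we have no correspondence between the Higgs bundles
for the resulting groups. We compare them transcendentally, by using the Hitchin
system of one group to compactify the Prym varieties of the other.

We do not treat groups which are not simply laced, cameral curves which are not
integral, or projective threefolds which are not $\QQ$-factorial. The last case
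is analogous to that of reducible curves.

\subsection{Some examples and applications}

\subsubsection{Affine Springer fibres}
Up to seminormalization, an affine Springer fibre of type $ADE$ depends only on
the associated threefold singularity (Corollary~\ref{springer}). For example,
$x^2+y^3+z^5+t^4$ can be read as a deformation of $E_8$ or of $E_6$. It follows
that the twelve-dimensional affine Springer fibres of slope $2/15$ for $E_8$ and
of slope $5/12$ for $E_6$ are homeomorphic.

\subsubsection{Intermediate Jacobians}
The intermediate Jacobians of a projective family of $\QQ$-factorial terminal
threefolds with smooth total space have a canonical compactification
(Theorem~\ref{threefolds}). Its fibres are reduced local complete intersections,
uniformized by affine Springer fibres. Its total space is smooth, as an orbifold,
when the family is versal for the singularities. There is no condition on
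$h^{3,0}$.

\subsubsection{Calabi--Yau threefolds}
For complete families of Calabi--Yau threefolds the total space is smooth even
without versality, and the symplectic form of Donagi and Markman extends to it
(Theorem~\ref{symplectic} and Corollary~\ref{CY}).

\subsection{Some history}
The abelianization of regular Higgs bundles goes back to Hitchin \cite{Hi} and
Faltings \cite{Fa}, among others, and took its general form in \cite{DG}. Fr\"uh
\cite{Fr} has recently given cameral data for classes of non-regular Higgs fields
whose centralizers have constant dimension. Our Higgs fields are generically
regular and their centralizers jump. We rely on Ng\^o's analysis \cite{Ng} of
this situation. The idea of deforming an affine Springer fibre inside a covering
of a family of compactified Jacobians is due to Laumon \cite{La}.

The threefolds $Z_a$ were studied by Szendr\H{o}i \cite{Sz}. Diaconescu, Donagi
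and Pantev \cite{DDP} identified their intermediate Jacobians with Hitchin fibres
away from the discriminant; see also \cite{Be}. The comparison of lattices and
periods in Section~\ref{sechitchin} is a version of their computation, and
Corollary~\ref{hitchin} extends the correspondence across the discriminant.
Anderson, Heckman and Katz \cite{AHK} proposed that a Hitchin system should
describe the limit of the intermediate Jacobian when a Calabi--Yau threefold
acquires a curve of singularities. The expectation that different hyperplane
sections of one threefold give equivalent theories also comes from physics
\cite{CNV,WX}. Dou\c{c}ot \cite{Do} has explained dualities of this kind in
type $A$ by Fourier transforms.

N\'eron models of intermediate Jacobians were constructed by Zucker \cite{Zu},
Clemens \cite{Cl} and, over an arbitrary base, Schnell \cite{Sch}. They are not
proper. Smooth proper models are known for hyperplane sections of cubic
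fourfolds, by Laza, Sacc\`a and Voisin \cite{LSV} and Sacc\`a \cite{Sac}; see
also \cite{DMS}. Their construction starts from a presentation by Prym varieties.
Theorem~\ref{threefolds} is the analogue for threefolds of the results of
\cite{AK,FGS} on curves with planar singularities. The form of our quotient
construction follows Mumford \cite{Mu}, with $N$ in the place of a toric variety.

\subsection{Notation}
We work with complex analytic spaces. An \emph{orbispace} is a separated analytic
Deligne--Mumford stack with trivial generic stabilizers, and an \emph{orbifold}
is a smooth one.

The group $G$ is simple, simply connected and simply laced, of rank $r\geq2$. For
$SL(2)$ see \ref{typeA}. We write $T$ for a maximal torus, $\tf$ for its Lie
algebra, $W$ for the Weyl group, and $Q\subset Q^*\subset\tf$ for the root and
weight lattices. Thus $T=Q\otimes\CC^*$, and $T^W$ is the centre of $G$. Since
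$r\geq 2$, each root maps $Q$ onto $\ZZ$, and the coinvariants $Q_W$ vanish. We put
$\cf=\tf/W$ and let $d_1\leq\dots\leq d_r$ be the degrees of $W$.

\part{Main results on Hitchin fibres and threefolds}

\section{Cameral covers and threefolds}

\subsection{Du Val surfaces}\label{duval}
Let $\varphi_0(y)$, $y\in\CC^3$, be the weighted homogeneous equation of the
Du Val singularity of the type of $G$. Let $m_1,\dots,m_r$ be a monomial basis of
its Jacobian ring, with $m_r=1$, and put
$$\varphi(y;c)=\varphi_0(y)+\sum c_im_i(y),\qquad S_c=\{y:\varphi(y;c)=0\}.$$
For smooth $S_c$ we have $H_2(S_c,\ZZ)=Q$, with monodromy group $W$. The period
$$\lambda(c)=[\Res\, dy/\varphi]\in H^2(S_c,\CC)=\tf$$
identifies the space of parameters $c$ with $\cf$, and $c_i$ with an invariant of
degree $d_i$. A singular $S_c$ is obtained topologically from a smooth one by
contracting spheres whose classes are the simple roots of the stabilizer of
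$\lambda(c)$. See \cite{Lo1,Sl}.

\subsection{Arcs}\label{arcs}
By an \emph{arc} we mean a point $a\in\cf(\CC[[t]])$ with $a(0)=0$ which is not
contained in the discriminant. It defines a threefold germ and a reduced affine
Springer fibre:
\begin{align*}
Z_a&=\{\varphi(y;a(t))=0\},\\
\Sp_a&=\{g\in G(\CC((t)))/G(\CC[[t]]):\operatorname{Ad}(g^{-1})\gamma_a\in\gf[[t]]\}.
\end{align*}
Here $\gamma_a$ is the lift of $a$ to the Kostant section.

If $Z_a$ is singular, it is an isolated cDV point. These are the Gorenstein
terminal threefold singularities, and they are rational \cite{Re}. Conversely, a
function $t$ with Du Val zero locus presents an isolated cDV point as some $Z_a$.
The type $A_1$ can always be avoided: use the function $z$ on $uv+z^2+w^k=0$ for
$k\geq3$, and $w-z^2$ on $uv+zw=0$.

\subsection{The Hitchin system}\label{setup}
Let $C$ be a smooth connected projective curve and $D$ a line bundle with a chosen
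square root. We assume that $\deg D>\max(0,\deg K_C)$, or that $D=K_C$ is ample.
A point $a\in\bigoplus H^0(C,D^{d_i})$ defines a cameral cover
$p:\widetilde C_a\to C$. Let $\cA$ be the open set where $\widetilde C_a$ is
integral. We call $a$ \emph{transversal} if it meets the discriminant of $\cf$
transversally. A general $a$ is transversal.

By homogeneity, the local equations $\varphi(y;a(t))=0$ glue to a threefold
$\pi:Z_a\to C$. For $a\in\cA$ it has isolated cDV singularities. The bundles
$D^{d_i}$ are globally generated and $D^{d_r}$ is very ample. In particular, the
total space of the family $(Z_a)$ is smooth.

By \cite{DG}, the sheaf of regular centralizers is
$$J_a=\big(p_*(Q\otimes\OO^*_{\widetilde C_a})\big)^W .$$
We shall use the following known results.

\smallskip\noindent
(H1) The Higgs bundles with characteristic in $\cA$ have automorphism group $T^W$.
Their moduli space $M$ is smooth, and $M\to\cA$ is flat and projective
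(\cite{Fa}, \cite[\S\S4.11, 4.14, 4.16]{Ng}).

\smallskip\noindent
(H2) The groups $P_a=H^1(C,J_a)$ form a smooth separated group $P$ over $\cA$,
which acts on $M$. For transversal $a$, the group $P_a$ is compact. The regular
Higgs bundles form a $P$-torsor \cite{DG}, which we trivialize by the Kostant
section. The resulting open subset $P\subset M$ is dense in each fibre
\cite[\S4.16]{Ng}.

\smallskip\noindent
(H3) For an arc $a$, the space $\Sp_a$ is connected and locally of finite type,
with projective components \cite{KL}. The reduced group
$\Pi=J_a(\CC((t)))/J_a(\CC[[t]])$ acts on it with a dense open free orbit. The
identity component $R$ of $\Pi$ is affine, and $\pi_0(\Pi)$ is finitely generated.
The rank of $\pi_0(\Pi)$ and the toric rank of $R$ both equal the split rank of
the generic fibre of $J_a$ \cite[\S\S3, 4.16]{Ng}.

\smallskip\noindent
(H4) Suppose that $a\in\cA$ restricts to such an arc at one point of $C$ and is
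transversal elsewhere. Then $\Pi\to P_a$ identifies $R$ with the maximal connected
affine subgroup of $P_a$. The group $\Pi$ acts freely and properly on
$P_a\times\Sp_a$, and $P_a\times^\Pi\Sp_a\to M_a$ is a holomorphic homeomorphism
\cite[\S\S4.8, 4.15]{Ng}.

\smallskip
In (H4), the maximal subgroup of finite type in $\Pi$ injects into $P_a$ because
$J_a$ and its N\'eron model have the same global sections $T^W$. The proofs in
\cite{Ng} of these geometric statements apply over $\CC$. When $D=K_C$, smoothness
holds because the obstruction space is dual to the Lie algebra of the automorphism
group, and density follows from (H3) by the product formula.

\section{Period systems}

\subsection{Families of cDV points}\label{families}
A \emph{cDV family} is a flat map $f:\cU\to B$ of complex manifolds whose fibres
are threefolds with isolated cDV singularities, and whose critical locus is finite
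over $B$. Let $\Delta\subset B$ be the discriminant, and
$j:B^0=B\setminus\Delta\to B$ the inclusion. We call $f$ \emph{generically nodal}
if the fibre over a general point of each component of $\Delta$ has a single
singular point, which is a node. We call $f$ \emph{versal} at a point if the
classifying map to the product of the semiuniversal deformation spaces of the
singular points of that fibre is a submersion.

When we work near a point $0\in B$, we replace $B$ by a small polydisc. Let
$x_1,\dots,x_k$ be the singular points over $0$. The groups $H_3(-,\ZZ)$ of their
Milnor fibres form a local system $L=\bigoplus L_i$ on $B^0$, of rank
$\mu=\sum\mu_i$. A loop $g$ in $B^0$ has a variation operator
$\Var_g:L^\vee\to L$. We write $L(b)\subset L$ for the corresponding local system
at a nearby point $b$. The intersection form $\langle\ ,\ \rangle$ gives a map
$L\to L^\vee$. Its cokernel $\Phi$ is the sum of the groups $H_2(-,\ZZ)$ of the
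links of the $x_i$, and we put $\mu_0=\rk\Phi$.

\subsection{Test discs}
A \emph{test disc} is a small disc in $B$, with coordinate $s$, which is
transversal to $f$ and meets $\Delta$ at most at its centre. A general small disc
through a given point is a test disc. We denote its monodromy by $h$. Two facts of
Picard--Lefschetz theory will be used \cite{AGV,Lo2}.

\smallskip\noindent
(V1) For a test disc through $0$, the operator $\Var_h$ is bijective. In
particular $\rk L^h=\mu_0$.

\smallskip\noindent
(V2) If $f$ is generically nodal, then $\pi_1(B^0)$ is generated by $\mu$
meridians, whose vanishing cycles form a basis of $L$. The Dynkin diagram of this
basis is connected on each $L_i$. A meridian with vanishing cycle $\delta$ has
variation $\eta\mapsto\pm\eta(\delta)\delta$, with a universal sign. If
$\mu_i>1$, every vanishing cycle $\delta\in L_i$ satisfies
$\langle L_i,\delta\rangle=\ZZ$.

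\smallskip
For the last assertion, note that $x_i$ deforms to an $A_2$ point and that all
vanishing cycles are conjugate up to sign.

Let $E$ be a quasi-unipotent local system on a punctured disc. We write
$E^{\geq0}$, $E^{>0}$ and $E^{>-1}$ for Deligne's extensions of $E\otimes\OO$. In a
flat basis, and in sectors, their sections are respectively $O(|\log s|^m)$,
$O(|s|^{\epsilon})$ and $O(|s|^{-1+\epsilon})$, for some $m$ and some
$\epsilon>0$. The dual of $E^{\geq0}$ is $(E^\vee)^{>-1}$.

A multivalued holomorphic section over $B^0$ of a vector bundle on $B$ is
\emph{mild} if each branch is $O(|s|^{-1+\epsilon})$ in the sectors of every test
disc. A mild section which is single-valued extends holomorphically to $B$.

\subsection{Local periods}
Near a singular point write $\cU=\{\Psi(x,b)=0\}\subset\CC^4\times B$. A
holomorphic germ $A(x,b)$ defines a section
$$[A]=\Res\,(A\,dx/\Psi^2)$$
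of $L_i^\vee\otimes\OO$ over $B^0$. These sections form a module over $\OO_{B,0}$,
which does not depend on the coordinates or on the equation. Let $\cH$ be the
direct sum of these modules over the points $x_i$.

\begin{prop}\label{brieskorn}
{\rm(a)} The module $\cH$ is free of rank $\mu$, and its formation commutes with
base change between cDV families.

{\rm(b)} On a test disc through $0$ we have $[A]\in(L^\vee)^{>-1}$ and
$[\Psi A]\in(L^\vee)^{>0}$.

{\rm(c)} There is an integer $K$, depending only on the singularities, such that
$[A]\in\mf_{B,0}\cH$ whenever $A(x,0)$ vanishes to order $K$.
\end{prop}

The proof is given in Section~\ref{secperiods}. We let $\Vl$ be the vector bundle
dual to $\cH$. Over $B^0$ we have $\Vl=L\otimes\OO$, so $\Vl/L$ is a family of
tori $(\CC^*)^\mu$.

\begin{defn}\label{period}
A \emph{period system} for $f$ consists of a polarizable variation $\Lambda$ of
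torsion free integral Hodge structures of weight $-1$ on $B^0$, a vector bundle
$V$ on $B$ extending $(\Lambda\otimes\OO)/F^0$, and, near each point of $B$, maps of
local systems
$$L\xrightarrow{\ \iota\ }\Lambda\xrightarrow{\ \rho\ }L^\vee ,$$
compatible with the inclusions $L(b)\subset L$. We require the following.

\smallskip\noindent
(P1) The map $\iota$ is injective, $\rho$ has finite cokernel, and
$g\gamma-\gamma=\iota\Var_g\rho(\gamma)$ for all local loops $g$ and all
$\gamma\in\Lambda$.

\smallskip\noindent
(P2) The map $L\to V$ extends to a map of vector bundles $\iota:\Vl\to V$.

\smallskip\noindent
(P3) On each test disc, $V$ is the image of $\Lambda^{\geq0}$. Moreover, let
$\Lambda_1\subset\Lambda_\QQ$ be the part where $h$ is unipotent, and let
$\nu=\log h$ on $\Lambda_1$. Then $\im\nu$ has type $(-1,-1)$ in the limit mixed
Hodge structure.

\smallskip
The system is \emph{saturated} if, at every point, $\rho$ is surjective and
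$\Lambda/\iota L$ is torsion free.
\end{defn}

By (P3), the sections of $\Lambda$ are mild sections of $V$. Hence $j_*\Lambda$ maps
to $V$. We put $\cJ^0=V/\Lambda$ over $B^0$, and $\cJ=V/j_*\Lambda$ over $B$. By (P1)
and (V1), the stalk of $j_*\Lambda$ at $0$ is $\ker\rho=\Lambda^h$, and $\rho\iota$ is
the intersection form.

\section{The main results}

We begin with the period system of the Hitchin fibration.

\begin{prop}\label{hitchinperiod}
The threefolds $Z_a$ form a generically nodal cDV family over $\cA$. The groups
$\Lambda_a=H_3(Z_a,\ZZ)/\mathrm{torsion}$ and $V_a=H^1(C,\Lie J_a)$ form a saturated
period system for it, and $P=\cJ$.
\end{prop}

\begin{thm}\label{local}
To each cDV family and each point $0$ of its base there is canonically attached a
normal complex space $N$, flat over a neighbourhood of $0$, which extends $\Vl/L$
together with its action of $\Vl$. It depends only on the germs of the family at
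the points $x_i$, it is the fibre product of the contributions of these points,
and it commutes with base change between cDV families. Moreover:

{\rm(a)} The fibres of $N$ are reduced local complete intersections. If the
family is versal at $0$, then $N$ is smooth.

{\rm(b)} For any presentation of the points $x_i$ as $Z_{a_i}$, with any groups
$G_i$, there is a holomorphic homeomorphism
$\CC^{(\mu-\mu_0)/2}\times\prod_i\Sp_{a_i}\to N_0$.
\end{thm}

For a period system, the formula $(v,u)\mapsto v+\iota u$ defines a map
$$q^0:(V\times_BN)|_{B^0}\longrightarrow\cJ^0 .$$

\begin{thm}\label{compact}
For every period system there is a unique orbispace $\Jb$, proper over $B$, whose
restriction to $B^0$ is $\cJ^0$ and is dense, and such that near each point of $B$
the map $q^0$ extends to a smooth morphism $q:V\times_BN\to\Jb$.

The morphism $q$ is surjective. The universal cover of the fibre $\Jb_0$ is the
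image of a holomorphic homeomorphism from the product of a vector space with
$\prod_i\Sp_{a_i}$. If the system is saturated, then $\Jb$ is a complex space with
irreducible fibres, and it contains $\cJ$ as the complement of an analytic subset
of codimension at least $2$.
\end{thm}

\begin{thm}\label{rigid}
Consider a saturated period system for a generically nodal family. Let $M$ be any
manifold, projective over $B$, which contains $\cJ$ as the complement of an
analytic subset of codimension at least $2$. Then the identity of $\cJ$ extends to
an isomorphism $\Jb\simeq M$.
\end{thm}

Here are two consequences.

\begin{cor}\label{hitchin}
For every $(G,C,D)$ as in \ref{setup}, the Hitchin fibration $M\to\cA$ is the space
$\Jb$ of the period system of the threefolds $Z_a$. If two threefolds $Z_a$ and
$Z_{a'}$, coming from any two such triples, have the same singularities, then
some complex space maps smoothly and surjectively to both Hitchin fibres.
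\end{cor}

\begin{cor}\label{springer}
Let $a$ and $a'$ be arcs for two groups $G$ and $G'$. If $Z_a$ and $Z_{a'}$ are
isomorphic singularities, then $\Sp_a$ and $\Sp_{a'}$ have isomorphic
seminormalizations. In particular they are homeomorphic. They are simply
connected, they have dimension $(\mu+\mu_0)/2$, and their irreducible components
form a torsor over $H_2(\mathrm{link},\ZZ)$.
\end{cor}

Proposition~\ref{hitchinperiod} is proved in Section~\ref{sechitchin}, and the
other statements in Sections~\ref{secmodels}--\ref{secend}.

\part{Basic examples}

\section{Some simple cases}

\subsection{The node}\label{node}
Let $\Psi=x_1^2+\dots+x_4^2-s$. The periods of $[A]$ over the vanishing sphere
$\delta$ are holomorphic, and that of $[1]$ is a nonzero constant. So
$\Vl=\OO\delta$. We shall see in \ref{tate} that $N$ is the universal cover of the
total space of the Tate curve $\CC^*/s^\ZZ$. Its fibre over $s=0$ is an infinite
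chain of projective lines. For nodal threefolds, Theorem~\ref{compact} is thus an
analytic form of Mumford's construction.

\subsection{Type $A$}\label{typeA}
For $G=SL(n)$ the threefold is $uv=\psi(z,t)$, where $\psi=0$ is the spectral curve.
The space $\Sp_a$ parametrizes fractional ideals of this curve of a fixed index
\cite{La}. Here Corollary~\ref{springer} expresses the familiar fact that these do
not depend on the projection. Every singular plane curve germ has a projection of
degree at least $3$, so nothing is lost locally by omitting $SL(2)$.

\subsection{Isomorphisms between different types}
If the quadratic part of the equation of $Z_a$ has rank at least $2$, then $Z_a$ has
the form $uv=\psi(z,t)$. Whatever the group, $\Sp_a$ is then homeomorphic to the
space of fractional ideals of a plane curve.

Write $(G,k)$ for the affine Springer fibre of the arc $a=(0,\dots,0,t^k)$, which is
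homogeneous of slope $k/d_r$. Permuting the variables gives the following
homeomorphic pairs.
$$
\begin{array}{l|l|c}
\text{threefold}&\text{affine Springer fibres}&\text{dimension}\\ \hline
x^2+y^3+z^4+t^2&(E_6,2)\ \text{ and }\ (A_2,4)&3\\
x^2+y^3+z^5+t^2&(E_8,2)\ \text{ and }\ (A_2,5)&4\\
x^2+y^3+z^5+t^3&(E_8,3)\ \text{ and }\ (D_4,5)&8\\
x^2+y^3+z^5+t^4&(E_8,4)\ \text{ and }\ (E_6,5)&12
\end{array}
$$
In the last two lines the threefold has no hyperplane section of type $A$.

\part{Basic structure results}

\section{Periods on a test disc}\label{secperiods}

\subsection{Proof of Proposition~\ref{brieskorn}}
We may assume that there is one singular point. Choose coordinates $(s,b')$ on $B$
such that $b'=0$ is the given test disc. By transversality we can take
$\Psi=\psi(x,b')-s$. The sections $[\Psi A]$ form the Brieskorn module $\cH''$. It is
finitely generated, and it generates $L^\vee\otimes\OO$ over $B^0$
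\cite[Ch.~8]{Lo2}. Since $\cH=\cH''+\nabla_s\cH''$, the same is true of $\cH$.

Now put $b'=0$. The Brieskorn lattice $H''=\Omega^4/d\psi\wedge d\Omega^2$ is free of
rank $\mu$ over $\CC\{s\}$. It lies in $(L^\vee)^{>0}$ because the singularity is
rational \cite{Sa1}. Hence $\nabla_s$ maps it bijectively onto a lattice $H$ with
$H''\subset H\subset(L^\vee)^{>-1}$. This proves (b).

Let $\cE\subset\OO_{\CC^4,0}$ be the space of functions $\xi(\psi)-\psi\dv\xi$, where
$\xi$ runs over the vector fields. Then $\cE\,dx$ contains $d\psi\wedge d\Omega^2$, and
its image in $H''$ is $(s-\nabla_s^{-1})H''$. Since
$\nabla_s(s-\nabla_s^{-1})=s\nabla_s$, we obtain
$$\OO_{\CC^4,0}/\cE\simeq H/sH,$$
which has dimension $\mu$. On the other hand $[\xi(\Psi)-\Psi\dv\xi]=0$, because the
corresponding form is exact. So $\cH/\mf_{B,0}\cH$ is a quotient of
$\OO_{\CC^4,0}/\cE$. By Nakayama's lemma $\cH$ has $\mu$ generators. It is therefore
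free, and its fibre is $\OO_{\CC^4,0}/\cE$. This space is the quotient of the
$4$-forms with a double pole along $\psi=0$ by the differentials of the $3$-forms
with a simple pole, so it depends only on the singularity. This proves (a).

The Jacobian ideal of $\psi$ contains $\mf^\mu$. Hence
$\mf^{k+\mu}\Omega^4\subset\nabla_s^{-1}(\mf^{k-1}\Omega^4)$ in $H''$. Iterating, we find
that $\mf^K\Omega^4\subset s^2H''$ for large $K$. As $\nabla_s(s^2H'')\subset sH$, this
proves (c). \qed

\medskip
Fix a test disc through $0$. By (b), on this disc $L^{\geq0}\subset\Vl$. Let
$\rf\subset\Vl_0$ be the space of values at $0$ of the sections of $L^{\geq0}$.

\begin{lem}\label{limit}
For every period system, the map
$(\Lambda^h/\iota L^h)\otimes\RR\to V_0/\iota\rf$ is bijective, and
$\dim\iota\rf=(\mu+\mu_0)/2$.
\end{lem}

\begin{proof}
By (P1) and (V1) we have $\iota L_\QQ=(h-1)\Lambda_\QQ$. So $\iota L_\QQ$ is the sum of
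$\im\nu$ and the non-unipotent part of $\Lambda_\QQ$. By (P3) we have $\nu^2=0$, hence
$\im\nu=\iota L^h_\QQ$. Moreover $\Lambda_1/\ker\nu$ has type $(0,0)$, and
$\ker\nu/\im\nu$ is pure of weight $-1$. Using (P3) again, we get
$$V_0/\iota\rf=\Lambda_{1,\CC}/(F^0+\im\nu_\CC)=(\ker\nu/\im\nu)_\CC/F^0 .$$
This gives the first assertion. The second follows, because $\Lambda^h/\iota L^h$ has
rank $2\rk V-\mu-\mu_0$.
\end{proof}

\section{Proof of Proposition~\ref{hitchinperiod}}\label{sechitchin}

Write $n=\rk V$. The family $(Z_a)$ is topologically trivial at infinity, because
large weighted spheres are transversal to all $S_c$ with $c$ bounded. So the usual
theory of vanishing cycles applies to it.

\subsection{Step 1: the lattice}
The exponential sequence of the identity component $J_a^0$ is
$$0\to\cQ_a\to\Lie J_a\to J_a^0\to0,\qquad\cQ_a=(p_*Q)^W .$$
We have $H^0(\cQ_a)=0$ and $H^2(\cQ_a)=Q_W=0$. The group $H^0(J_a^0)$ is finite, and
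$J_a/J_a^0$ has finite support and finite stalks. It follows that
$\exp:V_a\to P_a$ is surjective, and that its kernel has rank $-\chi(C,\cQ_a)$.

By \ref{duval}, $\chi(S_{a(t)})=1+\rk\cQ_{a,t}$. Hence
$\chi(Z_a)=\chi(C)+\chi(C,\cQ_a)$. Smoothing $Z_a$ lowers its Euler characteristic by
its total Milnor number $\mu$, and $P_a$ is compact for transversal $a$. Therefore
\begin{equation}\label{rank}
\rk\ker(V_a\to P_a)=2n-\mu .
\end{equation}
In particular, $P$ is a family of abelian varieties over the whole set $\cA^0$ where
$Z_a$ is smooth, and $M=P$ there. By (H2), $M\setminus P$ has codimension at least
$2$.

Let $a$ be transversal. Since each root maps $Q$ onto $\ZZ$, the fibres of $J_a$ are
connected. For the same reason, \ref{duval} gives $R^3\pi_!\ZZ=0$ and
$R^2\pi_!\ZZ=\cQ_a$. Thus
$$H_3(Z_a,\ZZ)=H^3_c(Z_a,\ZZ)=H^1(C,\cQ_a),$$
and the kernel of $\exp$ is this group modulo torsion. The two local systems
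$\Lambda$ and $\ker(\exp)$ on $\cA^0$ agree on a dense Zariski open set, so they agree.

\subsection{Step 2: condition (P1)}
Fix a point $0\in\cA$. Let $\iota$ be induced by the inclusion of the Milnor fibres
in $Z_a$, and $\rho$ by the restriction $H^3_c(Z_a)\to L^\vee$. The formula for the
monodromy is the definition of the variation. To prove (P1) and saturation, it is
enough to show that $H^3_c(Z_a,\ZZ)\to L^\vee$ is surjective for one nearby
transversal $a$. Indeed this map factors through $H^3(Z_a,\ZZ)\to L^\vee$, whose
transpose is $\iota$.

Let $C'\subset C$ be a union of small discs around the points $\pi(x_i)$, and put
$\cQ_a^*=(p_*Q^*)^W=R^2\pi_*\ZZ$. Our map is the composition
$$H^1(C,\cQ_a)\to H^1(C',\cQ_a)\to H^1(C',\cQ^*_a)=H^3(\pi^{-1}C',\ZZ)\to L^\vee .$$
The cameral curve at $0$ is integral, so the monodromy over the complement of
$\overline{C'}$ is all of $W$. The group $H^2_c(\cQ_a)$ of this complement is then
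$Q_W=0$, and the first arrow is onto. The sheaf $\cQ_a^*/\cQ_a$ is the constant sheaf
$Q^*/Q$, so the second arrow is onto. The cokernel of the third embeds in $H^4$ of
the part of $Z_0$ over $C'$. This vanishes, since that part is a Stein threefold.

\subsection{Step 3: condition (P2)}\label{forms}
Trivialize $D$ over $C'$, and let $t$ be a coordinate there. The module
$(\tf\otimes\OO_\tf)^W$ is free on the gradients of the $c_i$. The dual basis consists
of the vectors $\partial\lambda/\partial c_i$. So an element $\omega$ of
$V_a^\vee=H^0(C,K_C\otimes(\Lie J_a)^\vee)$ is, over $C'$, a multivalued $\tf$-valued
form
$$\omega=\sum u_i(t)\,\frac{\partial\lambda}{\partial c_i}(a(t))\,dt
=-\sum u_i(t)\,\Res\frac{m_i\,dy}{\varphi^2}\;dt,$$
with $u_i$ holomorphic.

Let $a$ be transversal. Since $R^3\pi_!\ZZ=0$, each class in $L$ is represented by a
cycle which avoids the singular fibres of $\pi$, that is, by a $1$-cycle in $C'$ with
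coefficients in $H_2(S_{a(t)})$. Up to a constant factor, its Serre pairing with
$\omega$ is the integral of $\omega$ over this $1$-cycle. By Fubini's theorem,
\begin{equation}\label{restriction}
\omega|_L=\mathrm{const}\cdot\Big[\sum u_i(t)m_i(y)\Big].
\end{equation}
Thus restriction to $L$ maps $V^\vee$ into $\cH$, which is (P2).

\subsection{Step 4: condition (P3)}\label{neron}
The condition on $\im\nu$ holds for every family of abelian varieties. Consider
the N\'eron model of $P$ on a test disc. Its Lie algebra is the image of
$\Lambda^{\geq0}$. This is classical in the case of semi-abelian reduction \cite{FC}.
The general case follows from the theorem of \cite{Ed}: the N\'eron model is the
scheme of Galois invariants in the Weil restriction of the N\'eron model after a
cyclic base change. By the N\'eron mapping property, $V$ is contained in the image
of $\Lambda^{\geq0}$.

For the reverse inclusion we must show that each section $\omega$ of $V^\vee$ lies in
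$(\Lambda^\vee)^{>-1}$. This holds for its non-unipotent component, by Step~3 and
Proposition~\ref{brieskorn}(b). Suppose that it fails for the unipotent component.
Then for some $k\geq1$ the section $s^k\omega$ lies in $(\Lambda^\vee)^{\geq0}$ and has a
nonzero leading coefficient $\omega_0\in F^1\Lambda_{1,\CC}^\vee$.

The kernel of $\exp$ is \'etale over $\cA$. So by \eqref{rank}, a subgroup of finite
index in $\Lambda^h$ consists of holomorphic sections of $V$. Hence $\omega_0$ vanishes
on $\Lambda^h$, and is a linear form on $\Lambda_1/\ker\nu$. This space has type $(0,0)$,
so $\omega_0=0$, a contradiction. This proves (P3).

The sections of $j_*\Lambda$ are now holomorphic sections of $V$. They lie in the
kernel of $\exp$ because $P$ is separated. Therefore $P=\cJ$.

\subsection{Step 5: the general singular threefold}
The threefold $Z_a$ is singular at $(y,t)$ exactly when $y$ is a singular point of
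$S_{a(t)}$ and $\sum a_i'(t)m_i(y)=0$. For each $t$, the map
$a\mapsto(a(t),a_r'(t))$ is surjective. Counting dimensions, we see that over a
general point of a component of $\Delta$, each singular point of $Z_a$ lies on a
surface $S_{a(t)}$ whose only singularity is an $A_1$ point.

At such points the critical scheme of the family is smooth, of dimension
$\dim\cA-1$, as one sees by varying $y$ and $a_r$. It is finite over $\cA$, hence
generically immersed. This means that the Tjurina number is generically $1$, so the
point is a node. The tangent hyperplane to $\Delta$ is $\sum\dot a_i(t)m_i(y)=0$. It
determines $t$, because $D^{d_r}$ is very ample. So there is only one node. \qed

\medskip
We record one more consequence of Step~4.

\begin{lem}\label{affine}
For every test disc through $0\in\cA$, the space $\iota\rf$ is the Lie algebra of the
maximal connected affine subgroup of $P_0$. This subgroup has toric rank $\mu_0$.
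\end{lem}

\begin{proof}
By Step~4, on the disc $P$ is the identity component of its N\'eron model. Make a
cyclic base change which gives semi-abelian reduction, and let $A$ be the abelian
part of the new special fibre. By \cite{Ed}, the map between the special fibres has
unipotent kernel. So our subgroup is the identity component of the kernel of
$P_0\to A$. On Lie algebras this map kills $\Lambda^{>0}$, and induces the projection
of $\Lambda_{1,\CC}/F^0$ to $(\ker\nu/\im\nu)_\CC/F^0\subset\Lie A$. Its kernel is
therefore $\iota\rf$. The toric rank is the rank of $\Lambda^h\cap\iota\rf$, which is
$\mu_0$ by Lemma~\ref{limit}.
\end{proof}

\section{Construction of local models}\label{secmodels}

In this section we construct a space $N$ which depends on choices. Independence of
the choices is proved in Section~\ref{secend}.

\begin{lem}\label{global}
Let $a$ be an arc such that $Z_a$ is singular. For $C=\PP^1$ and $D$ of large even
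degree, there is a point $a_0\in\cA$ with the following properties.

{\rm(1)} It vanishes at $t=0$ and is transversal elsewhere. Its germ at $t=0$ has the
same threefold singularity and the same affine Springer fibre as $a$.

{\rm(2)} The family of threefolds is versal at $a_0$.

{\rm(3)} Near $a_0$, the map $\iota:\Vl\to V$ is the inclusion of a subbundle.
\end{lem}

\begin{proof}
The isomorphism classes of $Z_a$ and $\Sp_a$ depend only on a finite jet of $a$
(\cite{GLS}, \cite[\S3.5]{Ng}). Let $a_0$ be a general section with this jet. It is
transversal away from $t=0$. Among the sections with this jet there is one which
vanishes at $t=1$ and has $a_r'(1)\neq0$. A general small perturbation of it gives a
Morsification of $\varphi_0$ near $t=1$, whose monodromy group is $W$. So the cameral
curve of $a_0$ is integral, and we have (1).

The monomials $t^km_i$ span the Tjurina algebra, which gives (2) when $\deg D$ is
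large.

For (3), we claim that every polynomial in $y$ has the form
$$\sum u_i(c)m_i+\xi(\varphi)-\varphi\dv\xi,$$
where $\xi$ is a polynomial vector field in $y$ depending polynomially on $c$. By
induction on the weighted degree it is enough to prove this for $c=0$. Let $e$ be
the Euler field, normalized by $e(\varphi_0)=\varphi_0$. For a Du Val singularity
$\dv e>1$. Hence for homogeneous $u$ the field $\xi=ue$ gives a nonzero multiple of
$u\varphi_0$. So the functions $\xi(\varphi_0)-\varphi_0\dv\xi$ include the ideal
$(\varphi_0)$, and therefore the whole Jacobian ideal. This proves the claim.

By the claim and Proposition~\ref{brieskorn}(c), $\cH$ is generated by the classes
$[t^km_i]$ with $k<K$, where $K$ does not depend on $D$. We have
$V^\vee=\bigoplus H^0(K_C\otimes D^{d_i-1})$. By \eqref{restriction}, the map
$V^\vee\to\cH$ is surjective once $\deg D>K$.
\end{proof}

\subsection{The slice}\label{slice}
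Let $B$ be a small polydisc around $a_0$ in $\cA$, and call its centre $0$. Restrict
$M$ and $P$ to $B$. Choose a decomposition $V=\Vl\oplus V'$.

We have $\pi_1(M)=\pi_1(P)$, because $M\setminus P$ has codimension at least $2$. This
group is the quotient of $\pi_1(P|_{B^0})=\Lambda\rtimes\pi_1(B^0)$ by the meridians of
$P|_\Delta$. The fibres of $P$ are connected, so these meridians can be taken in the
zero section, and they normally generate $\pi_1(B^0)$. So $\pi_1(M)$ is the group of
coinvariants of $\Lambda$. By (P1) and (V1),
$$\pi_1(M)=\Lambda/\iota L .$$
This holds for arbitrarily small $B$, so the same group is $\pi_1(M_0)$.

Let $\widetilde M$ be the universal cover of $M$. The bundle $V$ acts on it, and its
restriction to $B^0$ is $V/\iota L$. We claim that the projection $w:V/\iota L\to V'$
extends to $\widetilde M$. For $\gamma\in\Lambda$, the component $\gamma'$ of $\gamma$ in $V'$
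is single-valued and mild, hence holomorphic on $B$. The preimage of $P$ is covered
by the \'etale maps $V\to\widetilde M$, $v\mapsto\gamma\cdot\exp v$. In such a chart $w$ is
$v\mapsto v'+\gamma'$, which is holomorphic. The claim follows by Hartogs' theorem.

We define
$$N=w^{-1}(0).$$
The action of $V'$ gives an isomorphism $\widetilde M\simeq N\times_BV'$. Hence $N$ is a
manifold, flat over $B$, which extends $\Vl/L$ and its $\Vl$-action. Let $N^\reg$ be
the preimage of $P$. It is smooth over $B$, it is dense in each fibre, and it is the
locus where $\Vl$ acts with discrete stabilizers. In particular the fibres of $N$ are
reduced.

\subsection{Logarithms}\label{logs}
A \emph{logarithm} of $\eta\in L^\vee$ is a mild multivalued section $\ell$ of $\Vl$
whose continuation along each loop $g$ is $\ell+\Var_g\eta$. Logarithms exist: take
the component in $\Vl$ of any $\gamma\in\Lambda$ with $\rho(\gamma)=\eta$. Two logarithms of
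$\eta$ differ by a holomorphic section. Each $\delta\in L$ is a logarithm of its image
in $L^\vee$.

A logarithm is a single-valued section of $\Vl/L$. Translation by it extends to an
automorphism $\tau_\ell$ of $N$, namely the deck transformation $\gamma$ followed by the
action of a holomorphic section of $V$.

The irreducible components of $\widetilde M_b$ are the cosets of the image of
$\pi_1(P_b)=(j_*\Lambda)_b$ in $\Lambda/\iota L$. Therefore
\begin{equation}\label{components}
\{\text{irreducible components of }N_b\}=\coker\big(L\to L(b)^\vee\big),
\end{equation}
and $\tau_\ell$ acts on this set by adding $\eta$. For $b=0$ the set is $\Phi$.

\begin{lem}\label{fibre}
We have $\rf=\Lie R$, of dimension $(\mu+\mu_0)/2$. The space $\Sp_a$ is simply
connected, and there is a $\Vl_0$-equivariant holomorphic homeomorphism
$\Vl_0\times^{\rf}\Sp_a\to N_0$.
\end{lem}

\begin{proof}
The first assertion follows from (H4) and Lemmas~\ref{limit} and \ref{affine}.
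Consider the coverings
$$V_0\times^\rf\Sp_a\longrightarrow P_0\times^R\Sp_a\longrightarrow P_0\times^\Pi\Sp_a .$$
The first space is connected, and the last is homeomorphic to $M_0$. The group of the
first covering is $\pi_1(P_0/R)$, of rank $2n-\mu-\mu_0$. The group of the second is
$\pi_0(\Pi)$, of rank $\mu_0$ by (H3) and Lemma~\ref{affine}. So the composition
corresponds to a quotient of $\pi_1(M_0)$ of rank $2n-\mu$. But $\pi_1(M_0)$ is free
abelian of this rank. Hence $V_0\times^\rf\Sp_a$ is the universal cover, and it maps
homeomorphically onto $\widetilde M_0$. The function $w$ vanishes on $\Sp_a$, which is a
connected union of compact varieties containing the origin. Restricting to $w=0$
gives the result.
\end{proof}

The lemma gives a continuous equivariant map $\beta:N_0\to\Vl_0/\rf$. The function
$\beta\circ\tau_\ell-\beta$ is invariant under $\Vl_0$, so it is constant on each component
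of $N_0$. Since $N_0$ is connected, it is constant.

\subsection{Arbitrary families}\label{anymodel}
Let $f$ be any cDV family and $0\in B$. For each singular point $x_i$ choose a
presentation as in \ref{arcs}, and a Hitchin system $M_i\to\cA_i$ as in
Lemma~\ref{global}. By versality, the germ of $f$ at $x_i$ is induced by some map
$B\to\cA_i$. Choose such a map, with an isomorphism of the families. Let $N_i$ be the
pull-back of the space constructed above, and let $N$ be the fibre product of the
$N_i$ over $B$. We call any such $N$ \emph{a local model}.

It is flat over $B$, with reduced fibres which are local complete intersections. It
is smooth outside $N\setminus N^\reg$, which has codimension at least $2$, so it is
normal. A test disc in $B$ maps to a test disc in $\cA_i$ or misses its discriminant.
So \ref{logs} and Lemma~\ref{fibre} carry over to $N$, with $\prod\Sp_{a_i}$ in the
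place of $\Sp_a$. Comparing the dimensions in Lemmas~\ref{limit} and \ref{fibre}, we
find that
\begin{equation}\label{injective}
\iota:\rf\to V_0\ \text{ is injective for every period system.}
\end{equation}

\part{Proofs of the main results}

\section{Proof of Theorem~\ref{compact}: the local case}\label{seccompact}

We fix a period system, a point $0\in B$ and a local model $N$. We construct $\Jb$
near $0$, and call it $Y$. The following lemma says that a proper and cocompact
action on the central fibre remains so on the nearby fibres.

\begin{lem}\label{stability}
Let $X\to B$ be a complex space with commuting fibrewise actions of two groups $H$
and $H'$, each a product of a vector space and a finitely generated abelian group.
Suppose that $H$ acts freely and properly, and that $X/H$ is proper over $B$. Suppose
given a real vector space $E$, a map $m_0:X_0\to E$ which is bounded on compact sets,
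and a homomorphism $\chi:H\times H'\to E$, such that
$$m_0(kx)=m_0(x)+\chi(k).$$
If the restrictions of $\chi$ to $H$ and to $H'$ are both proper with compact cokernel,
then over a neighbourhood of $0$ the group $H'$ acts properly and $X/H'$ is proper
over $B$.
\end{lem}

\begin{proof}
A partition of unity gives a continuous $H$-equivariant map $m:X\to E$. On $X_0$ the
difference $m-m_0$ is $H$-invariant, so it is bounded by some $c$. For $k\in H'$ put
$$e(k,x)=m(kx)-m(x)-\chi(k).$$
This is a cocycle in $k$ and a continuous function on $H'\times X/H$. It is bounded by
$2c$ over $0$.

Choose $A\geq4(2c+1)$ so large that each $k\in H'$ is a sum of at most
$1+2|\chi(k)|/A$ elements with $|\chi|\leq A$. Shrink $B$ so that $|e(k,x)|\leq2c+1$
whenever $|\chi(k)|\leq A$. The cocycle relation then gives, for all $k$ and $x$,
$$|e(k,x)|\leq\tfrac12|\chi(k)|+2c+1 .$$
Hence $|m(kx)-m(x)|\geq\frac12|\chi(k)|-2c-1$, and the action is proper.

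Given $x$, choose $k$ such that $\chi(k)$ is within a fixed distance of $-m(x)$. Then
$|m(kx)|\leq\frac12|m(x)|+c'$, for a constant $c'$. By iteration, every orbit meets the
set $|m|\leq2c'+1$. This set is proper over $B$.
\end{proof}

\subsection{Step 1: the group}
Let $\gamma\in\Lambda$, and let $\ell$ be a logarithm of $\rho(\gamma)$. By (P1), the section
$\gamma-\iota\ell$ of $V$ is single-valued. By (P2) and (P3) it is mild. So it is
holomorphic on $B$, and the pair $(\gamma,\ell)$ acts on $V\times_BN$ by
$$(v,u)\longmapsto(v+\gamma-\iota\ell,\ \tau_\ell u).$$
The pairs $(\iota\delta,\delta)$ act trivially. Modulo these, the pairs form an abelian
extension of $\Gamma=\Lambda/\iota L$ by the holomorphic sections of $\Vl$. The latter
group is divisible, so the extension splits.

We obtain an action of $\Vl\times\Gamma$ on $V\times_BN$. Over $B^0$ it is free, and the
quotient map is $q^0$. We put
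$$\widetilde Y=(V\times_BN)/\Vl,\qquad Y=[\widetilde Y/\Gamma].$$

\subsection{Step 2: properness}
Let $\widetilde M=N\times_BV'$ be the fibre product of the pull-backs of the covers
$\widetilde M_i$, and let $\Gamma^M$ be the product of their deck groups. Trivialize all
the vector bundles. We apply Lemma~\ref{stability} to
$$X=V\times_BN\times_BV',\qquad H=V\times\Gamma^M,\qquad H'=\Vl\times\Gamma\times V'.$$
The actions commute, because over $B^0$ they are translations. The quotient $X/H$ is
the fibre product of the Hitchin spaces, so it is proper. Put
$$E=V_0\oplus(\Vl_0/\rf)\oplus V'_0\oplus\Phi_\RR,\qquad
m_0(v,u,v')=(v,\beta(u),v',\bar u).$$
Here $\bar u$ is the average of the labels \eqref{components} of the components of
$N_0$ through $u$. Every element of $H\times H'$ changes $m_0$ by a constant, and this
defines $\chi$.

By \eqref{injective}, the map $\Vl_0\to V_0\oplus\Vl_0/\rf$ is injective. Its cokernel is
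$V_0/\iota\rf$. So the hypothesis on $H'$ amounts to the bijectivity of
$$\Gamma\otimes\RR\longrightarrow(V_0/\iota\rf)\oplus\Phi_\RR .$$
The second component is induced by $\rho$. It is surjective, with kernel
$(\Lambda^h/\iota L^h)\otimes\RR$. For $\gamma\in\Lambda^h$ we may take $\ell=0$, so this kernel
maps bijectively to $V_0/\iota\rf$ by Lemma~\ref{limit}. The hypothesis on $H$ is the
same statement for the period systems of the $M_i$.

Thus, after shrinking $B$, the action of $\Vl\times\Gamma$ on $V\times_BN$ is proper. Its
stabilizers are compact, so they lie in the torsion subgroup of $\Gamma$. Hence
$\widetilde Y$ is a complex space, $Y$ is an orbispace which is proper over $B$, and
$q:V\times_BN\to Y$ is smooth and surjective. By Lemma~\ref{fibre} there is a
holomorphic homeomorphism
\begin{equation}\label{cover}
V_0\times^{\rf}\prod\Sp_{a_i}\longrightarrow\widetilde Y_0 .
\end{equation}
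By \eqref{injective}, its source is the product of a vector space with
$\prod\Sp_{a_i}$. It is simply connected.

\subsection{Step 3: the saturated case}
Here $\Gamma$ is torsion free, so $Y$ is a complex space. By \eqref{components} and the
surjectivity of $\rho$, the group $\Gamma$ permutes the components of each fibre of
$V\times_BN$ transitively. So the fibres of $Y$ are irreducible, and the image of
$V\times_BN^\reg$ is the orbit of the zero section under $V$. The stabilizer of the zero
section is closed in $V$, is \'etale over $B$, and equals $\Lambda$ over $B^0$. It is
therefore $j_*\Lambda$, and the orbit is $\cJ$.

\subsection{Step 4: uniqueness}\label{unique}
Let $Y'$ be an orbispace, proper over $B$, whose restriction to $B^0$ is $\cJ^0$ and is
dense. Suppose that $q^0$ extends to a smooth morphism $V\times_BN\to Y'$. This morphism
is invariant under $\Vl\times\Gamma$ over $B^0$. It is then invariant everywhere, because
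its source is normal and $Y'$ is separated. So it descends to a proper \'etale
morphism $Y\to Y'$. This is representable, since the stabilizers of $Y$ act faithfully
on local charts. It is a finite \'etale morphism of degree one, hence an isomorphism.

\section{Proof of Theorem~\ref{rigid}}\label{secrigid}

We work near a point $0$, and prove that $Y\simeq M$ for \emph{every} choice of the
local model $N$. The two spaces agree outside codimension $2$, so the issue is to
exclude flops. Let $\Theta$ be a relatively very ample line bundle on $M$, and $\theta$
its Chern class. We show that $\theta$ extends to $\widetilde Y$ and has non-negative
degree on the compact curves of the central fibre. Cohomology has rational
coefficients in this section.

\subsection{Step 1: nodes}\label{tate}
Suppose that there is a single singular point, a node with equation as in
\ref{node}. The Tate curve defines a saturated period system with $V=\Vl$. Its space
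$Y=N/\ZZ$ is a proper flat family of integral curves, on which the zero section is a
relatively ample Cartier divisor. The same is true of the Weierstrass model of the
Tate curve. Both spaces are normal, and they agree outside codimension $2$. So they
have the same homogeneous coordinate ring and are isomorphic.

Hence every local model of a node is the one described in \ref{node}. It is smooth,
and over $s=0$ it is a chain of divisors $D_k$, $k\in\ZZ$, each a bundle of projective
lines.

\subsection{Step 2: polarizations}
We return to the general case. On a smooth fibre, $\theta$ is an invariant alternating
form on $\Lambda$. Consider a meridian with vanishing cycle $\delta$. By (P1) and (V2),
invariance under it means that
$$\theta(\gamma,\iota\delta)=c_\delta\,\rho(\gamma)(\delta)\qquad\text{for all }\gamma\in\Lambda,$$
with a constant $c_\delta\neq0$. The monodromy pairing of a degenerating family of
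polarized abelian varieties is positive, so $c_\delta$ has a universal sign. If
$\langle\delta,\delta'\rangle\neq0$, antisymmetry gives $c_\delta=c_{\delta'}$.

By (V2), the $L_i$ are therefore orthogonal for $\theta$, and on each of them $\theta$ is a
multiple of the intersection form, with a universal sign. The same argument applies
to an ample class on the Hitchin space $M_i$. So some positive multiple $\theta_i$ of
the pull-back of that class to $N_i$ agrees with $\theta$ on $L_i$.

The restriction of $q$ to $0\times N^\reg$ maps to $\cJ\subset M$, so we can pull $\theta$
back to $N^\reg$. The class
$$\kappa=\theta-\sum\theta_i\in H^2(N^\reg)$$
vanishes on the fibres over $B^0$.

\subsection{Step 3: $\kappa$ vanishes over $B^0$}
In the Leray spectral sequence, $\kappa$ defines an element of $H^1(B^0,L^\vee_\QQ)$. Its
restriction to a meridian $g$ is computed by evaluating $\kappa$ on certain $2$-tori.
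Such a torus is swept out, along $g$, by the circle $\exp([0,1]\gamma)$ of an element
$\gamma\in L^g$. This $\gamma$ is a holomorphic section of $\Vl$ on the small disc bounded
by $g$. So the torus bounds a solid torus in $N^\reg$, and the restriction is zero.

Let $g_1,\dots,g_\mu$ be the generators of (V2), with vanishing cycles $\delta_1,\dots,
\delta_\mu$. We have shown that our cocycle takes $g_k$ to a multiple of
$\langle-,\delta_k\rangle$. The coboundary of $\eta\in L^\vee_\QQ$ takes $g_k$ to
$\pm\eta(\delta_k)\langle-,\delta_k\rangle$. Since the $\delta_k$ form a basis, our cocycle
is a coboundary.

So the restriction of $\kappa$ over $B^0$ comes from $H^2(B^0)$. It is zero, because the
zero section extends over the contractible space $B$.

\subsection{Step 4: positivity}
By Step~3, $\kappa$ is a locally finite sum of classes of divisors lying over $\Delta$.
Each component of $\Delta$ belongs to just one of the points $x_i$.

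If $\mu_i>1$, the fibre of $N$ over a general point of that component is irreducible,
by \eqref{components} and (V2). There is then a single divisor over it. This divisor
is principal, so its class is zero. If $\mu_i=1$, the divisors are the pull-backs of
the Cartier divisors $D_k\subset N_i$ of Step~1. We absorb their contribution into
$\theta_i$. After this change, $\theta$ is the restriction to $N^\reg$ of
$$\widetilde\theta=\sum\theta_i\in H^2(N).$$

We claim that $\theta_i$ has non-negative degree on every compact curve in the central
fibre of $N_i$. If $\mu_i>1$, it comes from an ample class. If $\mu_i=1$, the curve is a
fibre of some $D_k$. Move it over a general point $b$ of the discriminant of $x_i$, and
embed it in $N$ by the zero sections of the other factors. Near $b$ the spaces $N$ and
$Y$ are smooth. The closure in $Y$ of a general member of $|\Theta|$ is there a Cartier
divisor, whose class on $N$ is $\widetilde\theta$. It does not contain the image of our
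curve, because that image meets $\cJ$. This proves the claim.

The map $V\times_BN\to\widetilde Y$ is a bundle with contractible fibres. So we may regard
$\widetilde\theta$ as a class on $\widetilde Y$, which equals $\theta$ over $\cJ$. By
\eqref{cover}, every irreducible compact curve in $\widetilde Y_0$ lies in a translate of
the image of $\prod\Sp_{a_i}\subset N_0$. Hence
\begin{equation}\label{nef}
\widetilde\theta\ \text{ has non-negative degree on every compact curve in }\widetilde Y_0 .
\end{equation}

\subsection{Step 5: conclusion}
Meromorphic functions on $\cJ$ extend to the normal space $Y$. So the identity of $\cJ$
is a bimeromorphic map between $Y$ and $M$. After shrinking $B$, Hironaka's theorem
gives a composition $p:X\to M$ of blow-ups, with smooth centres away from $\cJ$, such
that $p':X\to Y$ is holomorphic. Put $\widetilde X=X\times_Y\widetilde Y$. The class
$p'^*\widetilde\theta-p^*\theta$ on $\widetilde X$ vanishes over $\cJ$. So it is the class of a
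locally finite $\QQ$-divisor $E$, which is exceptional over both $M$ and $\widetilde Y$.

We use the negativity lemma \cite[Lemma~3.39]{KM} in the following form: an
exceptional divisor of a projective modification which is nef on one fibre is $\leq0$
near that fibre. This reduces to the usual form if one subtracts a small multiple of
an effective divisor whose negative is relatively ample, and uses the openness of
ampleness.

The divisor $-E$ is nef on the fibres of $\widetilde X\to\widetilde Y$, since $\theta$ is
ample. So $E\geq0$. Now let $m\in M_0$. The preimage under $p$ of a small ball around
$m$ is simply connected, so it lifts to $\widetilde X$. By \eqref{nef}, $E$ is nef on every
lift of $p^{-1}(m)$. So $E\leq0$ near these lifts. We conclude that $E=0$ near the
central fibre.

It follows that a curve over $0$ which is contracted by $p'$ has degree zero for
$p^*\theta$, and so is contracted by $p$. The fibres of $p'$ are connected and projective.
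Hence, after shrinking $B$, the map $p$ factors through a holomorphic map $Y\to M$. This
is a proper modification of a manifold by a normal space, and it has no exceptional
divisor. It is therefore an isomorphism. \qed

\section{Proof of Theorems~\ref{local} and \ref{compact}}\label{secend}

\subsection{Independence of the choices}\label{independence}
Let $N$ and $N'$ be two local models of the same family. We show that the identity
of $\Vl/L$ extends to an isomorphism between them. We may assume that there is one
singular point. Let $M\to\cA$ and $M'\to\cA'$ be the two Hitchin systems.

Embed $B$ in $B\times\cA$ as the graph of the first classifying map. Our family is the
restriction of the family pulled back from $\cA$. Since $\cA'$ is versal, the second
classifying map, with its isomorphism of families, extends to $B\times\cA$ \cite{GLS}.
So we may replace $B$ by $B\times\cA$. The pull-back of $M$ to $B$ is then a manifold.

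Apply Section~\ref{secrigid} to the period system of $M$ and the local model $N'$. It
identifies $\widetilde Y=N'\times_BV'$ with a covering of $M$ whose restriction to $B^0$
is $V/\iota L$. This covering is $\widetilde M$. The projection to $V'$ agrees with $w$ over
$B^0$, hence everywhere. Therefore $N'=w^{-1}(0)=N$.

The pull-back of a local model is a local model, so $N$ commutes with base change.
Over $\prod\cA_i$ it is smooth by construction. This base is smooth over the product of
the semiuniversal bases, so $N$ is smooth over that product, and then over every
versal base. The other assertions of Theorem~\ref{local} were proved in
Lemma~\ref{fibre} and in \ref{anymodel}. \qed

\subsection{Gluing}
Let $Y$ be the space constructed near $0$ in Section~\ref{seccompact}. Let $b$ be a
nearby point, and $N(b)$ the local model at $b$. We show that $Y$ has the defining
property of $\Jb$ at $b$ as well.

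We first claim that, near $b$, addition extends to a smooth morphism
$$\Vl\times_BN(b)\longrightarrow N.$$
By \ref{independence} it is enough to prove this in the situation of \ref{slice}.
There, Section~\ref{secrigid} applied at $b$ gives a smooth morphism
$V\times_BN(b)\to M$. Over $B^0$ it lifts to $\widetilde M$. Its source is normal, so the
lift extends. The composition of the lift with $w$ is the projection to $V'$.
Restricting to $w=0$ proves the claim.

The composition
$$V\times_B\Vl\times_BN(b)\longrightarrow V\times_BN\longrightarrow Y$$
is therefore smooth. It factors through the projection $(v,u)\mapsto v+\iota u$ onto
$V\times_BN(b)$, since it does so over $B^0$. Hence $V\times_BN(b)\to Y$ is smooth.

By \ref{unique}, the spaces constructed near different points agree on overlaps, by
isomorphisms which extend the identity of $\cJ^0$. They glue to $\Jb$. This completes
the proof of Theorem~\ref{compact}. \qed

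\subsection{The corollaries}
The first assertion of Corollary~\ref{hitchin} follows from
Proposition~\ref{hitchinperiod} and Theorem~\ref{rigid}. For the second, the two
threefolds have the same space $N_0$, and we take $V_a\times V_{a'}\times N_0$.

For Corollary~\ref{springer}, let $\Sigma\subset N_0$ be the union of the connected compact
analytic subsets through the origin. By Theorem~\ref{local} it depends only on the
singularity. By Lemma~\ref{fibre} it is a closed analytic subset, and both $\Sp_a$ and
$\Sp_{a'}$ map onto it by holomorphic homeomorphisms. So their seminormalizations are
analytically isomorphic. The isomorphism is algebraic, since finite unions of their
components are projective. The remaining assertions follow from Lemma~\ref{fibre},
(H3) and \eqref{components}. \qed

\part{Some applications}

\section{Families of projective threefolds}\label{secthreefolds}

\begin{thm}\label{threefolds}
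Let $f:\cX\to B$ be a flat projective morphism of complex manifolds whose fibres are
$\QQ$-factorial terminal threefolds. The family of intermediate Jacobians
$$H^3(X_b,\CC)\big/\big(F^2+H^3(X_b,\ZZ)\big)$$
of the smooth fibres extends canonically to an orbispace $\Jb$, proper and flat over
$B$, with the following properties.

{\rm(a)} The fibres are reduced local complete intersections. If $X_b$ has the singular
points $Z_{a_i}$, then the universal cover of $\Jb_b$ is homeomorphic to the product of a
vector space with $\prod\Sp_{a_i}$.

{\rm(b)} It is an orbifold over the locus where $f$ is versal.

{\rm(c)} If $R^4f_*\ZZ$ is locally constant, then $\Jb$ is a complex space with
irreducible fibres. It then contains the N\'eron model of \cite{Sch} as the complement
of an analytic subset of codimension at least $2$.
\end{thm}

For example, the theorem applies to the $\QQ$-factorial terminal members of any base
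point free linear system on a smooth projective fourfold.

The fibres of $f$ are Gorenstein, so $f$ is a cDV family. Put
$\Lambda=R^3f_*\ZZ(2)/\mathrm{torsion}$ on $B^0$. By Theorems~\ref{local} and
\ref{compact}, it is enough to make $\Lambda$ into a period system.

\subsection{Step 1: condition (P1)}
Let $\iota$ and $\rho$ be given by inclusion of the Milnor fibres and restriction to them.
They are transposes of each other under Poincar\'e duality. For a smooth nearby fibre
$X_b$ we have $H^2(X_0)=H^2(X_b)$, and an exact sequence
$$H^3(X_b,\ZZ)\xrightarrow{\ \rho\ }L^\vee\longrightarrow H^4(X_0,\ZZ)\longrightarrow
H^4(X_b,\ZZ)\longrightarrow0 .$$
A projective threefold with rational singularities is $\QQ$-factorial if and only if
its second and fourth Betti numbers are equal (\cite{NS}, \cite[Theorem~1]{PP}). So
$\rho$ has finite cokernel, and (P1) holds. Under the assumption of (c), $\rho$ is
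surjective and the system will be saturated.

\subsection{Step 2: the bundle $V$}
Let $\cM$ be the zeroth cohomology of the direct image of the filtered
$\mathcal D$-module $\OO_\cX$. By \cite{Sa2} this direct image is strict, and $\cM$
underlies a pure Hodge module. We number its filtration so that over $B^0$ it is the
Hodge filtration of $H=R^3f_*\CC$. Thus $F^3\cM=f_*\omega_{\cX/B}$.

A test disc is transversal to $f$, hence non-characteristic for the direct image. So
the restrictions of the sheaves $F^p\cM$ to the disc form the Hodge filtration of the
corresponding Hodge module on the disc (\cite[\S3.5]{Sa2}, \cite[Lemma~2.25]{Sa3}).
Its summand supported at the centre is the kernel of
$H^4(X_0,\QQ)\to H^4(X_b,\QQ)$, which is zero by Step~1. Saito's formula for the
filtration of an intermediate extension \cite[\S3.2]{Sa2} now gives, on the disc,
\begin{equation}\label{saito}
F^3\cM=F^3H^{>-1},\qquad F^2\cM=F^2H^{>-1}+\nabla_sF^3H^{>-1}.
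\end{equation}
In particular the restriction of $F^2\cM$ to each test disc is torsion free. So the
fibres of $F^2\cM$ have constant dimension, and it is a vector bundle. We let $V$ be its
dual. Then $\cJ=V/j_*\Lambda$ is the space defined in \cite{Sch}.

\subsection{Step 3: condition (P2)}
Let $m=\dim\cX$, and trivialize $\omega_B$. By strictness, $F^2\cM$ is the zeroth direct
image of the complex
\begin{equation}\label{complex}
\Omega_\cX^{m-1}\longrightarrow\Omega_\cX^m\otimes f^*F_1\mathcal D_B ,
\end{equation}
placed in degrees $-1$ and $0$. On a Stein neighbourhood of a singular point, a section
of $F^2\cM$ is therefore a sum of classes of relative holomorphic $3$-forms and of their
first Gauss--Manin derivatives. These have the form $[A]$, which proves (P2).

\subsection{Step 4: condition (P3)}
On a test disc, let $\omega\in F^3H^{>-1}$. It is a relative holomorphic $3$-form, so
$\omega|_L\in(L^\vee)^{>0}$ by Proposition~\ref{brieskorn}(b). Recall that $\iota L_\QQ$ is
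the sum of $\im\nu$ and the non-unipotent part of $\Lambda_\QQ$. It follows that
$\omega\in H^{\geq0}$, and that its leading coefficient in the unipotent part $H_1$ is
killed by $\nu$. Hence $\nabla_s\omega\in H^{>-1}$. By \eqref{saito} we get
$V^\vee=F^2H^{>-1}$, so $V$ is the image of $\Lambda^{\geq0}$.

We have also shown that $F^3H_1\subset\ker\nu$. So the Hodge types $(p,q)$ of $H_1/\ker\nu$
satisfy $p,q\leq2$, and those of $\im\nu$ satisfy $p,q\leq1$. Taking orthogonal
complements gives $\im\nu\subset F^1H_1$. Thus $\im\nu$ has type $(1,1)$ in $H_1$, that is,
type $(-1,-1)$ in $\Lambda_1$. \qed

\section{The Calabi--Yau integrable system}

Let $f$ be as in Theorem~\ref{threefolds}. Suppose that $\Omega$ is a section of
$\omega_{\cX/B}$ for which
\begin{equation}\label{complete}
T_B\longrightarrow F^2\cM=V^\vee,\qquad\xi\longmapsto\nabla_\xi\Omega,
\end{equation}
is an isomorphism. Then $V=T^*B$, and a cycle $\gamma\in\Lambda$ becomes the closed
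$1$-form $d\int_\gamma\Omega$. So the canonical symplectic form of $T^*B$ descends to a
form $\sigma$ on $\cJ^0$. This is the integrable system of Donagi and Markman \cite{DM}.

\begin{thm}\label{symplectic}
In this situation $\Jb$ is an orbifold, and it is a manifold if $R^4f_*\ZZ$ is locally
constant. The form $\sigma$ extends to a holomorphic symplectic form on $\Jb$, for which
$\Jb\to B$ is a proper Lagrangian fibration.
\end{thm}

\begin{proof}
The point is to extend $\sigma$ as a K\"ahler differential. Smoothness will follow from
this.

\smallskip\noindent{\bf Step 1.}
Consider one singular point $x_i$. As in \ref{independence}, embed $B$ in the versal
base $B_1=B\times\cA_i$, over which the local model is a manifold. Extend the germ of
$\Omega$ at $x_i$ to the family over $B_1$. The transpose of
$\nabla\Omega:T_{B_1}\to\cH$ is a map $\alpha:\Vl\to T^*B_1$, with
$\alpha(\delta)=d\int_\delta\Omega$. Pulling back the canonical form by $\alpha$ gives a
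$2$-form $\sigma_i$ on $\Vl$, which descends to $\Vl/L_i$.

We claim that $\sigma_i$ extends to the local model. By Hartogs' theorem it is enough
to work on $N^\reg$, near a general point of the discriminant. Let $s$ be an equation of
the discriminant there, and $\delta$ the vanishing cycle. The space $N^\reg$ is covered by
the charts $u\mapsto\tau_\ell\exp u$. In such a chart our form is
$\sigma_i+d\alpha(\ell)$. Up to a holomorphic section, $\ell$ is a constant multiple of
$\delta\log s$. By Proposition~\ref{brieskorn}(b) we have $\int_\delta\Omega=sv$, with $v$
holomorphic. Now
$$d\alpha(\delta\log s)=\frac{ds}{s}\wedge d(sv)=ds\wedge dv$$
is holomorphic, which proves the claim.

\smallskip\noindent{\bf Step 2.}
Restrict the forms $\sigma_i$ over $B$, and add them to the canonical form of $V=T^*B$.
We obtain a section of $\Omega^2$ on $V\times_BN$. It equals $q^*\sigma$ over $B^0$, because
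the Liouville form is additive on the fibres of $T^*B$. Pulling back by a local section
of $q$, we see that on any small \'etale chart $U$ of $\Jb$ the form $\sigma$ extends to a
section of $\Omega_U^2$.

Let $U^\reg$ be the locus where $V$ acts with discrete stabilizers. It is smooth over
$B$, and its complement has codimension at least $2$. A section $v$ of $V=T^*B$ defines a
vertical vector field. The contraction of $\sigma$ with this field is, up to sign, the
pull-back of the $1$-form $v$. This holds over $B^0$, hence on $U^\reg$. These fields span
the vertical tangent spaces of $U^\reg$. So $\sigma$ is nondegenerate on $U^\reg$, and the
fibres are Lagrangian.

\smallskip\noindent{\bf Step 3.}
Let $n=\dim B$. The space $U$ is a normal local complete intersection. The image of
$\sigma^n$ in the invertible sheaf $\omega_U$ has no zeros on $U^\reg$, so it is a generator.
But the image of $\Omega_U^{2n}\to\omega_U$ is the product of $\omega_U$ with the Jacobian
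ideal of $U$. This ideal is therefore trivial, and $U$ is smooth. Since $\sigma^n$ has no
zeros, $\sigma$ is symplectic.
\end{proof}

\begin{cor}\label{CY}
Let $X$ be a projective $\QQ$-factorial terminal threefold with $\omega_X\simeq\OO_X$ and
$H^1(X,\OO_X)=0$. Let $B$ be the space of pairs consisting of a point of the Kuranishi
space of $X$ and a nonzero holomorphic $3$-form on the corresponding threefold. Then the
Donagi--Markman system extends over all of $B$ to a proper flat Lagrangian fibration on
a holomorphic symplectic orbifold.
\end{cor}

\begin{proof}
The Kuranishi space is smooth \cite{Na}. Since $X$ is $\QQ$-factorial, the exceptional
curve of a small resolution of any node is homologically trivial over $\QQ$. By
\cite[\S5]{FL}, which builds on \cite{NS}, $X$ then has a first order deformation which
generates $T^1$ at every singular point. So the total space of the Kuranishi family is
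smooth. The family is projective because $H^2(X,\OO_X)=0$. The nearby fibres are
terminal. They are $\QQ$-factorial by Step~1 of Section~\ref{secthreefolds}, since
$L^\vee\to L(b)^\vee$ is surjective. So Theorem~\ref{threefolds} applies.

It remains to check that \eqref{complete} is an isomorphism for the tautological form
$\Omega$. By strictness and \eqref{complex}, the quotient $F^2\cM/F^3\cM$ is the relative
$\operatorname{Ext}^1$ sheaf of $\Omega^1_{\cX/B}$ with values in $\omega_{\cX/B}$. In this
quotient $\nabla_\xi\Omega$ is, up to sign, the Kodaira--Spencer class of $\xi$ times
$\Omega$. So at a point of $B$ over $X$, the kernel of \eqref{complete} is contained in the
direction which rescales $\Omega$. That direction maps to $\Omega$, which is nonzero in the
fibre of $V^\vee$ because $F^3H^{>-1}$ is a subbundle of $F^2H^{>-1}$. Thus
\eqref{complete} is injective at that point. By openness of versality,
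$\dim B\geq h^{2,1}(X_b)+1=\rk V$ for a nearby smooth fibre $X_b$. So it is an
isomorphism.
\end{proof}

\end{document}
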